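\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\nn}{\mathbf n}
\newcommand{\aut}[1]{\text{\rm Aut\,}(#1)}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Automorphism groups without pseudoconvexity]
{The Greene--Krantz conjecture and\\ semicontinuity without pseudoconvexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A picture that contains ever smaller copies of itself cannot be drawn freely:
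the spot toward which the copies shrink dictates all the rest. A bounded domain
in $\CC^n$ with noncompact automorphism group is an object of this kind. One
expects that, if its boundary is smooth, the spot in question cannot be
infinitely flat.

\begin{definition}
A point $q\in\partial\Omega$ is an {\it orbit accumulation point} if
$\varphi_j(p)\to q$ for some $p\in\Omega$ and $\varphi_j\in\aut\Omega$. It is of
{\it finite type} \cite{DA} if
$\operatorname{ord}(r\circ\gamma)/\operatorname{ord}(\gamma-q)$ is bounded over
all nonconstant holomorphic germs $\gamma\colon(\CC,0)\to(\CC^n,q)$, where $r$ is
a defining function. A {\it boundary disc} is a nonconstant holomorphic map from
the unit disc $\DD$ into $\partial\Omega$.
\end{definition}

The expectation is the conjecture of Greene and Krantz \cite{GK93}. It is often
posed for pseudoconvex domains only. In its general form (see \cite{Kr}) it reads:

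\begin{quote}
\it Every orbit accumulation point of a bounded domain with $\mathcal C^\infty$
boundary is of finite type.
\end{quote}

Earlier work relies on convexity, on the way in which the orbit approaches the
boundary, or on boundary regularity of the automorphisms. Kim and Krantz \cite{KK}
excluded exponentially flat points of convex domains in $\CC^2$; see also
\cite{Kr}. S.-Y. Kim \cite{SYK} treated hyperbolic accumulation points, and
Zimmer \cite{Z} treated uniformly nontangential approach in convex domains. Kim
and Ninh \cite{KN} studied holomorphic vector fields tangent to a hypersurface of
infinite type in $\CC^2$.

We shall assume nothing about the Levi form, the dimension, the manner of
approach, or the boundary behavior of automorphisms. The main result is the
following:

\begin{theorem}\label{main}
Let $\Omega\subset\CC^n$ be a bounded domain with $\mathcal C^\infty$ boundary,
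not necessarily pseudoconvex. If one orbit accumulation point lies on no boundary
disc, then every point of $\partial\Omega$ is of finite type.
\end{theorem}

Thus the conjecture holds for all domains without boundary discs, however flat
their boundaries may be. We do not settle the case in which every orbit
accumulation point lies on a boundary disc; see Remark \ref{last}.

The method applies equally to automorphisms of varying domains. Say that
$\Omega_j\to\Omega$ {\it in the $\mathcal C^2$-topology} if there are
diffeomorphisms $\overline\Omega\to\overline\Omega_j$ tending to the identity in
$\mathcal C^2$ norm.

\begin{theorem}\label{semi}
Let $\Omega\subset\CC^n$ be a bounded domain with $\mathcal C^\infty$ boundary,
without boundary discs, and with $\aut\Omega$ compact. If $\Omega_j\to\Omega$ in
the $\mathcal C^2$-topology, then for all large $j$ there is an injective Lie
group homomorphism $\aut{\Omega_j}\to\aut\Omega$.
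\end{theorem}

This covers all domains of finite type, and so all bounded real-analytic domains,
pseudoconvex or not. Semicontinuity was proved for strongly pseudoconvex domains
in \cite{GK82}, \cite{GKKS}. Greene and Kim \cite{GrK} proved it for convex
domains and for pseudoconvex domains of finite type in $\CC^2$. They were stopped
in higher dimensions by the convergence problem of the scaling method.

Here the domain is not rescaled. We rescale only one constant vector field, and
obtain a complete holomorphic vector field $X$ on $\Omega$. Rescaling has been
used to produce one-parameter groups since Frankel \cite{Fr} and Bedford and
Pinchuk (see \cite{BP}), and the idea of studying the generator at a parabolic
boundary point is due to the latter. For this one needs $X$ to be smooth up to the
boundary. That is supplied by a general fact, which requires neither Condition R
nor any hypothesis about discs:

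\begin{theorem}\label{smooth}
On any bounded domain in $\CC^n$ with $\mathcal C^\infty$ boundary, the generator
of every one-parameter group of automorphisms is $\mathcal C^\infty$ up to the
boundary.
\end{theorem}

\smallskip
\noindent{\it Notation and tools.} All domains lie in $\{|x|<1/2\}$. We write
$\delta$ for the distance to $\partial\Omega$, $\nn$ for the inner unit normal,
and $r$ for a smooth defining function equal to $-\delta$ in $\Omega$ near the
boundary. Put $\theta=-2i\,\partial r$, so that $-dr(v)=\im\theta(v)$. Vector
fields are regarded as maps into $\CC^n$, and $\HH$ is the upper half-plane. The
constants $c,C>0$ may change from line to line.

We use the {\it cross theorem} \cite{JP} in the following form. Let
$D_1\subset\CC$ and $D_2\subset\CC^n$ be convex domains. Let $A_i\subset D_i$ be
convex and open; $A_1$ may also be a real interval. Let $\omega_i$ be the relative
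extremal function of $A_i$ in $D_i$, normalized to have values in $[0,1]$. Then a
bounded separately holomorphic function on $(A_1\times D_2)\cup(D_1\times A_2)$
extends holomorphically, with the same bound, to $\{\omega_1+\omega_2<1\}$.

\section{Escaping automorphisms and the flow they produce}

Suppose that $\Omega_j\to\Omega$ in the $\mathcal C^2$-topology, and that
$\varphi_j\in\aut{\Omega_j}$ converge locally uniformly to
$\varphi\colon\Omega\to\overline\Omega$. Then, as in Cartan's theorem,
\begin{equation}\label{dich}
\varphi(\Omega)\subset\partial\Omega\quad\text{or}\quad\varphi\in\aut\Omega .
\end{equation}
Indeed, if $\varphi(x)\in\Omega$, Cauchy's estimates for $\varphi_j^{-1}$ give
$\det d\varphi(x)\ne0$. By Hurwitz's theorem $\varphi$ is open, so
$\varphi(\Omega)\subset\Omega$. The same applies to a limit of the
$\varphi_j^{-1}$, which is then the inverse of $\varphi$.

Since $\Omega$ need not have a plurisubharmonic exhaustion, we begin with a
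substitute. It is a quantitative relative of the propagation theorem of Hanges and
Treves \cite{HT}.

\begin{lemma}\label{prop}
There is $N$ with the following property. Let $D$ be $\Omega$, or $\Omega_j$ with
$j$ large. Let $G\colon\DD\to D$ be holomorphic and
$0<\varrho\le\operatorname{dist}(G(0),\partial D)$. Let $f$ be holomorphic, with
$|f|\le1$, on the set of points of $D$ within distance $\varrho$ of $G(\DD)$. Then
the germ of $f$ at $G(\zeta)$ extends, with the same bound, to the ball about
$G(\zeta)$ of radius $(\varrho(1-|\zeta|))^N$.
\end{lemma}

\begin{proof}
Put $g(\zeta,v)=f(G(\zeta)+v)$ near $v=0$. Suppose that $g$ extends with bound $1$
to $\{|\zeta-a|<u,\ |v|<e\}$, where $u\le c(1-|a|)$ and $e\le c\varrho$. The image
of $\{|\zeta-a|<3u\}$ has small diameter. Hence there is a circular cone $\Gamma$
of half-angle $\pi/4$ such that $G(\zeta)+v\in D$ for all these $\zeta$ and all
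$v\in\Gamma$ with $|v|<e$. A cone is not thin at its vertex. So the cross theorem
extends $g$ with bound $1$ to $\{|\zeta-a|<2u,\ |v|<c'e\}$, where $c'$ depends
only on $n$.

We may start with $a=0$ and $u=e=c\varrho$. By first doubling the radius and then
moving the center, we reach a given $\zeta$ in
$O\big(\log\frac1{\varrho(1-|\zeta|)}\big)$ steps.
\end{proof}

\begin{proposition}\label{flow}
Suppose that $\varphi$ is constant, and fix $p\in\Omega$. Then there is a
holomorphic vector field $X\not\equiv0$ on $\Omega$ whose complex flow
$\Phi_\tau\colon\Omega\to\Omega$ exists for $\im\tau\ge0$. In particular
$\Phi_t\in\aut\Omega$ for real $t$. Moreover $J_\tau=\det d\Phi_\tau$ satisfies
\begin{equation}\label{jac}
|J_{is}(p)|\ge cs^{-C}\qquad(s\ge2).
\end{equation}
\end{proposition}

\begin{proof}
Let $x_j=\varphi_j(p)$, and let $i\nu_j$ be the inner unit normal at the point of
$\partial\Omega_j$ nearest to $x_j$. Fix a closed ball $K\subset\Omega$. Choose
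$\lambda_j>0$ so that $X_j=\lambda_j(d\varphi_j)^{-1}\nu_j$ has $\max_K|X_j|=1$.
Since $d\varphi_j\to0$, we have $\lambda_j\to0$. The flow of $X_j$ is
$$
\Psi^j_\tau(x)=\varphi_j^{-1}\big(\varphi_j(x)+\lambda_j\tau\nu_j\big).
$$
On any compact subset of $\Omega\times\HH$ it is defined for large $j$, because
$\tau\nu_j$ points inward near the limit point. A subsequence converges to a
holomorphic map $\Phi\colon\Omega\times\HH\to\overline\Omega$.

As $y\downarrow0$ we have $\Phi_{iy}\to\mathrm{id}$ in the interior of $K$, and
hence on $\Omega$ by Vitali's theorem. By Hurwitz's theorem $J_\tau$ has no zeros,
so $\Phi_\tau(\Omega)\subset\Omega$. The identity
$X_j\circ\Psi^j_\tau=\partial_\tau\Psi^j_\tau$, used at $\tau=iy$ with $y$ small
and fixed, shows that the $X_j$ are locally bounded. So we may assume
$X_j\to X\not\equiv0$, and $\Phi$ is the flow of $X$. Composing with the local
flow extends $\Phi$ to $\im\tau\ge0$ and locally a little beyond.

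To prove \eqref{jac}, put $G_j(\tau)=\Psi^j_\tau(p)$ and
$D_j(\tau)=\det d\varphi_j(G_j(\tau))$. Let $T_0\le T\le\lambda_j^{-1/3}$, with
$T_0$ a large constant. Then $G_j$ is defined on
$Q=\{\im\tau>1/2,\ |\tau|<T\}$, and $G_j(2i)\to\Phi_{2i}(p)\in\Omega$. Let $Q'$ be
a hyperbolic disc of $Q$ centered at $2i$, of radius $O(\log T)$, which contains
the hyperbolic unit neighborhood of $\{\im\tau\ge1,\ |\tau|\le T/2\}$.

By Lemma \ref{prop}, $\varphi_j$ extends boundedly to the balls of radius $T^{-C}$
about the points of $G_j(Q')$. These balls meet $\Omega_j$ in connected sets. Thus
$|D_j|\le T^C$ on $Q'$. After increasing $C$, we also have
$|\varphi_j-x_j|\le2T^{-2}$ at all points of $\Omega_j$ within distance $T^{-C}$ of
$G_j(Q')$.

For real $t$ with $|t|\le T$, the vector $(i-t)\nu_j$ points inward throughout
$B(x_j,4T^{-2})$, since its normal component there is $1+O(1/T)$. Consequently
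$\Psi^j_{i-t}$ is defined and bounded at all points of $\Omega_j$ within distance
$T^{-C}$ of $G_j(Q')$. Its Jacobian at $G_j(t+i)$ is $D_j(t+i)/D_j(2i)$. Taking
$T=2|t|+T_0$ and applying Lemma \ref{prop} once more, we get
$$
|D_j(t+i)/D_j(2i)|\le C(1+|t|)^C\qquad(|t|\le\lambda_j^{-1/3}/3).
$$
Cauchy's estimates for $\varphi_j^{-1}$ give $|D_j(2i)|\ge c\lambda_j^n$.

Now consider the harmonic function $\log|D_j(\tau)/D_j(2i)|-C\log|\tau|$ on
$\{\im\tau>1,\ |\tau|<\lambda_j^{-1/3}/3\}$. It is at most $C$ on the straight part
of the boundary. On the circular part it is at most $C\log(1/\lambda_j)$, and this
part has harmonic measure $O(\lambda_j^{1/3})$ at any fixed $\tau$. Letting
$j\to\infty$ gives $|J_{2i}(p)/J_\tau(p)|\le C|\tau|^C$.
\end{proof}

We also need to know how far the flow continues backward as an analytic function,
whether or not it stays in $\Omega$. (Compare \cite{Fo}, which treats Stein
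manifolds.)

\begin{definition}
The {\it lifetime} $U(x)\in(0,\infty]$ of $x\in\Omega$ is the supremum of those
$s$ for which $x$ has a neighborhood $V$ such that, for every bounded holomorphic
$f$ on $\Omega$, the function $f\circ\Phi$ extends holomorphically to
$V\times\{\im\tau>-s\}$.
\end{definition}

The extension of $f\circ\Phi$ takes its values in $\overline{f(\Omega)}$, as one
sees by considering $1/(f-a)$. In particular $\Phi$ extends to a bounded map into
$\CC^n$, still denoted by $\Phi$. It follows that
\begin{equation}\label{life}
|X|\le C/U,\qquad U\circ\Phi_\tau=U+\im\tau\quad(\im\tau\ge0).
\end{equation}
Applying the same remark to $f\circ\Phi_{is}$, with $f$ a polynomial, gives
\begin{equation}\label{hull}
f(\Phi_\tau(x))\in\overline{f(\Phi_{is}(\Omega))}
\qquad\text{if } U(x)+\im\tau>s>0 .
\end{equation}

Furthermore, {\it $-U$ is plurisubharmonic}. To see this, fix $s>0$ and set
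$$
v_k(x)=\frac1k\log\sup_{|f|\le1}\frac{|\partial_\tau^k(f\circ\Phi)(x,is)|}{k!}.
$$
The family of functions $f\circ\Phi$ is invariant under real translations of
$\tau$. So Cauchy's estimates and Hartogs' lemma show that the upper regularization
of $\limsup v_k$ is $-\log(s+U)$. Hence $-s\log(1+U/s)$ is plurisubharmonic, and it
decreases to $-U$ as $s\to\infty$.

\section{Smoothness of one-parameter groups up to the boundary}

\begin{proof}[Proof of Theorem \ref{smooth}]
In this proof $\Phi_t$ is any one-parameter group of automorphisms and $X$ is its
generator.

\smallskip
{\it Step 1: growth.} Let $B\subset\Omega$ be an internally tangent ball of fixed
radius, and let $B'$ be the concentric ball of half that radius. Then $\Phi$ is
bounded and separately holomorphic on
$(\RR\times B)\cup(\{|\im\tau|<c\}\times B')$. By the cross theorem it extends
boundedly to $|\im\tau|<c\,\delta(x)$. Thus $|X|\le C/\delta$. For a holomorphic
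polynomial $f$, put $f_t=(\det d\Phi_t)\,f\circ\Phi_t$. Cauchy's estimates give
\begin{equation}\label{quot}
|(f_t-f)/t-\operatorname{div}(fX)|\le C|t|\,\delta^{-n-2}.
\end{equation}

{\it Step 2: tangency.} Let $u$ be holomorphic with $|u|\le\delta^{-m}$, and let
$\chi\in\mathcal C^\infty(\overline\Omega)$. Then $\int_{r<-\epsilon}u\chi$ has a
limit as $\epsilon\to0$, bounded by $C\|\chi\|_{\mathcal C^m}$. This is Bell's
integration by parts \cite{Be}. Namely, take a $(0,1)$ vector field $\bar L$ with
$\bar Lr=1$ near the boundary, write $1=\bar L^m(r+\epsilon)^m/m!$ there, and move
the derivatives onto $\chi$.

For holomorphic polynomials $f,g$, a change of variables gives
$\int_\Omega f_t\bar g=\int_\Omega f\,\overline{g_{-t}}$. By \eqref{quot} and the
preceding estimate we may differentiate at $t=0$. Stokes' theorem then yields
$$
\lim_{\epsilon\to0}\int_{r=-\epsilon}f\bar g\,\re(Xr)\,dS=0 .
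$$
Holomorphic functions of polynomial growth have distribution boundary values, and
the products $f\bar g$ span a dense subspace of
$\mathcal C^\infty(\partial\Omega)$. So the boundary value of $Xr=\sum X^kr_k$ is
purely imaginary.

\smallskip
{\it Step 3: reflection.} Near a boundary point write
$\Omega=\{\im w>\psi(z,\re w)\}$ with $z\in\CC^{n-1}$. Call a function {\it flat}
if all its derivatives are $O(\delta^N)$ for every $N$. By Borel's lemma there are
smooth functions $\tilde r_k$ and $\omega$, equal on $\partial\Omega$ to $r_k$ and
$\re w$, whose $\bar w$-derivatives are flat. Then $(z,\omega)$ are smooth
coordinates in which $\Omega=\{\im\omega>0\}$.

All derivatives of $H=\sum X^k\tilde r_k$ have polynomial growth,
$\partial_{\bar\omega}H$ is flat, and the boundary value of $H$ is imaginary.
Extend $H$ by $-\overline{H(z,\bar\omega)}$. The two boundary values match, so we
obtain a distribution in $\omega$, depending smoothly on $z$, whose
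$\bar\omega$-derivative is smooth in all variables. By the Cauchy--Pompeiu formula
$H$ is smooth up to the boundary.

Hence $\mathsf MX=(H,\partial_{\bar z_1}H,\dots,\partial_{\bar z_{n-1}}H)$ is
smooth up to the boundary, where $\mathsf M$ is the smooth matrix with rows
$(\tilde r_k)$ and $(\partial_{\bar z_b}\tilde r_k)$. Let $\mathcal L$ be the
complex Hessian of $r$, and let $L_b=\partial_{z_b}-(r_{z_b}/r_w)\partial_w$. Then
$$
\mathsf Mv=\big(\partial r(v),\mathcal L(v,L_1),\dots,\mathcal L(v,L_{n-1})\big)
+O(\delta|v|).
$$
Consequently, for $A'$ large,
\begin{equation}\label{inv}
|\mathsf Mv|\ge cA'\delta|v|\quad
\text{wherever }\mathcal L\ge A'\delta\text{ on }\ker\partial r .
\end{equation}

{\it Step 4: a maximum principle.} The Levi form may be degenerate or indefinite.
We use the weight $e^{A|x|^2}$, familiar from Kohn's work \cite{Ko}, to force a
maximum into the region where \eqref{inv} applies.

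Fix $k\ge1$ and put $S_k=(1+\sum_{|\alpha|\le k}|\partial^\alpha X|^2)^{1/2}$. Then
$\log S_k$ is plurisubharmonic, and $S_k\le C\delta^{1-m}$ for some $m\ge2$. Let
$W(d)=d^m(d+\epsilon)^{2-m}$, so that $2/d\le W'/W\le m/d$. The function
$W(-r)e^{A|x|^2}S_k$ attains its maximum at some $x_0\in\Omega$. We claim that, for
$A$ large, this maximum is bounded independently of $\epsilon$. Below, $c$ and $C$
are independent of $A$ and $\epsilon$, and $C_A$ is independent of $\epsilon$.

We may assume that $d=\delta(x_0)<1/A$. The second derivative test at $x_0$, in the
directions of $\ker\partial r$, gives $(W'/W)\mathcal L\ge A$. So \eqref{inv} holds
with $A'=A/m$. Differentiating $\mathsf MX$ up to $k$ times, we obtain
$$
cAd\,S_k(x_0)\le CS_{k-1}(x_0).
$$
On the normal segment from $x_0$ to depth $1/A$, the factor $e^{A|x|^2}$ changes by
a bounded ratio. Maximality therefore gives $S_k\le CS_k(x_0)(d/\delta)^2$ there.
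Integrating along the segment,
$$
S_{k-1}(x_0)\le C_A+Cd\,S_k(x_0).
$$
For $A$ large the two inequalities give $d\,S_k(x_0)\le C_A$, which proves the
claim.

Letting $\epsilon\to0$, we get $S_k\le C_k\delta^{-2}$ for every $k$. Integration
along normals now shows that all derivatives of $X$ are bounded.
\end{proof}

\section{The zeros of the vector field}

From now on $X$ is the field of Proposition \ref{flow}. It is smooth on
$\overline\Omega$, and $\Phi$ extends continuously to
$\overline\Omega\times\overline\HH$. On $\partial\Omega$ the function
$h=\theta(X)$ is real and nonnegative. Let $Z$ be the zero set of $X$ in
$\overline\Omega$; it is nonempty by \eqref{life}. The goal of this section is to
find a point of $Z$ at which $dX=0$.

\begin{lemma}\label{dist}
For $x\in\Omega$ and $\im\tau\ge0$, put $E=(2+|\tau|)/\delta(x)$. Then:
\begin{itemize}
\item[(1)] $\|d\Phi_\tau(x)^{\pm1}\|\le E^C$, and $U\ge\im\tau$ on the ball
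$B(\Phi_\tau(x),E^{-C})$.
\item[(2)] $Z\subset\partial\Omega$, and $dX$ is nilpotent on $Z$.
\item[(3)] If $q\in Z$ and $d$ is small, then $\Phi_{is}(q+d\nn)$ stays in
$\Omega\cap B(q,d^{3/4})$ for real $s$ with $|s|\le d^{-1/(4n)}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Cauchy's estimates give $\|d\Phi_\tau(x)\|\le C/\delta(x)$. Since $X$ is
bounded, the orbit of $x$ maps $\{\im\tau>-c\,\delta(x)\}$ into $\Omega$. Applying
Lemma \ref{prop} to this disc and to the map $\Phi_{-t}$, we get
$\|d\Phi_t(x)^{-1}\|\le E^C$ for real $t$.

The harmonic function $\log|J_\tau(x)|$ is bounded above on $\HH$. So it equals the
Poisson integral of its boundary values minus $a(x)\im\tau$, for some $a(x)\ge0$.
By \eqref{jac} and Harnack's inequality in $x$, we have
$\log|J_{is}(x)|=O(\log s)$. Hence $a(x)=0$, and $|J_\tau(x)|\ge E^{-C}$. This
bounds $d\Phi_\tau(x)^{-1}$. By the inverse function theorem, $\Phi_\tau(\Omega)$
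contains a ball of the stated size, and \eqref{life} applies on it.

(2) Let $q\in Z$ and $A=dX(q)$. If $q\in\Omega$, then $d\Phi_\tau(q)=e^{\tau A}$ is
bounded on $\overline\HH$ and has polynomially bounded inverse. So $A=0$, and
Cartan's uniqueness theorem gives $X\equiv0$, which is false. Thus
$q\in\partial\Omega$.

Put $x=q+e^{-T}\nn$ and let $T\to\infty$. By Gronwall's inequality
$\Phi_{T\sigma}(x)\to q$ uniformly for small $\sigma\in\HH$. By Vitali's theorem
the same holds uniformly on every segment $[0,\sigma]$ with $\sigma\in\HH$. Along
this trajectory the coefficient matrix of the variational equation tends uniformly
to $\sigma A$. Exponential dichotomies are stable under small perturbations
\cite{Co}, so
$$
\liminf_{T\to\infty}T^{-1}\log\|d\Phi_{T\sigma}(x)^{\pm1}\|\ge\pm\re(\sigma\mu)
$$
for every eigenvalue $\mu$ of $A$. By (1), $|\re(\sigma\mu)|\le C$ for all
$\sigma\in\HH$. Hence $\mu=0$.

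(3) The maps $e^{tA}$, $t\in\RR$, preserve the tangent space at $q$. So
$\theta_qA$ is a multiple of $\theta_q$, and it vanishes because $A$ is nilpotent.
As long as the trajectory stays in $\Omega\cap B(q,d^{3/4})$, Duhamel's formula
gives
$$
\Phi_{is}(q+d\nn)=q+d\,e^{isA}\nn+O(d^{5/4}).
$$
Here $|d\,e^{isA}\nn|=o(d^{3/4})$, and $r=-d+O(d^{5/4})$ at this point. So the
trajectory cannot leave $\Omega\cap B(q,d^{3/4})$.
\end{proof}

The sign of $h$ prevents forward orbits from approaching the boundary quickly.

\begin{lemma}\label{depth}
Let $\tau(u)$ be a $\mathcal C^1$ path starting at $0$ with $\im\tau'>0$, and let
$x\in\Omega$. If the curve $\Phi_{\tau(u)}(x)$ has length $\ell$ and ends at $y$,
then
$$
\frac1{\delta(y)}\le Ce^{C\ell}
\Big(\frac1{\delta(x)}+\int\frac{|\tau'|^2}{\im\tau'}\,du\Big).
$$
\end{lemma}

\begin{proof}
Let $h'$ be the derivative of $h$ along the tangent vector $-i\nn$. Since $h\ge0$,
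we have $|h'|\le C\sqrt h$. Taylor's formula along the normal and the
Cauchy--Riemann equations give, near the boundary,
$$
\theta(X)=h+i\delta h'+O(\delta|X|+\delta^2),
$$
where $h$ and $h'$ are evaluated at the nearest boundary point. Therefore
\begin{align*}
\frac{d\delta}{du}=\im(\tau'\theta(X))
&\ge h\im\tau'-C|\tau'|\big(\delta\sqrt h+\delta|X|+\delta^2\big)\\
&\ge-C\delta^2|\tau'|^2/\im\tau'-C\delta|\tau'X| .
\end{align*}
Away from the boundary the last bound holds trivially with $-r$ in place of
$\delta$. Now apply Gronwall's inequality to $-1/r$.
\end{proof}

The next proposition is the heart of the proof. The idea is to find a ball in
$\Omega$ all of whose orbits have long lifetimes and nearly maximize a given
function. Harnack's inequality then makes the derivative of that function along
$X$ much smaller than the radius of the ball.

\begin{proposition}\label{key}
For every holomorphic polynomial $f$, there is a point $q\in Z$ at which
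$\re f|_Z$ is maximal and $df(q)\circ dX(q)=0$.
\end{proposition}

\begin{proof}
Put $\phi=|x|^2+\re f$ and $M=\max_Z\phi$. It suffices to find $q\in Z$ with
$\phi(q)=M$ and $\partial\phi(q)\circ dX(q)=0$. One then replaces $f$ by $jf$ and
lets $j\to\infty$.

\smallskip
{\it Step 1: an extremal problem.} Let $T\to\infty$. Let $\eta=\eta(T)\ge1/T$ tend
to $0$ so slowly that $\phi\le M+o(\eta)$ on
$\overline\Omega\cap\{|X|\le e^{-T/5}\}$. Put $\epsilon=\eta/T$ and
$\beta=1/(8n)$. Call a triple $(x,s,d)$, with $x\in\Omega$, {\it admissible} if
$$
U(x)\ge s,\quad\delta(x)\ge d>0,\quad e^{T/4}\le s\le e^T,\quad sdT\le1 .
$$
Its {\it score} is $\phi(\Phi_{is}(x))+\epsilon\log(sd^\beta)$.

Apply Lemma \ref{dist}(3) at a maximum point of $\phi|_Z$, with $s=e^T$ and
$d=e^{-4nT}$. This gives an admissible triple with score $M+\eta/2+o(\eta)$. Fix an
admissible $(x,s,d)$ whose score is within $\epsilon$ of the supremum. Put
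$x_0=\Phi_{is}(x)$ and $\phi_0=\phi(x_0)$. By \eqref{life},
$\phi_0\le M+o(\eta)$. Hence, for large $T$,
$$
s\ge e^{T/3},\qquad d\ge e^{-CT},\qquad\phi_0\ge M-\eta .
$$
Write $\phi(y)=\phi_0+\re g(y)+|y-x_0|^2$, where $g$ is a holomorphic polynomial
with $g(x_0)=0$. We record three facts, in which $c\in(0,1)$ is any fixed constant.

\smallskip
(A) {\it If $U(y)/s+\im\sigma\ge c$, then
$\phi(\Phi_{s\sigma}(y))\le\phi_0+2\epsilon T$.}

This follows from \eqref{life} and \eqref{hull}, because $\phi$ is a supremum of
real parts of polynomials.

\smallskip
(B) {\it If $\delta(y)\ge cd$, $U(y)\ge cs$, $\im\sigma\ge c$ and
$U(y)/s+\im\sigma\ge c|\sigma|^{2/3}$, then
$\phi(\Phi_{s\sigma}(y))\le\phi_0+C\epsilon(1+|\sigma|)^{1/2}$.}

Put $\sigma'=\sigma-ic/2$. By \eqref{life}, the orbit of $y$ over the segment
$[0,s\sigma']$ has length at most $C|\sigma|^{1/3}\log(2+|\sigma|)$. Since
$s\le1/d$, Lemma \ref{depth} gives
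$$
\delta(\Phi_{s\sigma'}(y))\ge d':=d\exp\big(-C(1+|\sigma|)^{1/2}\big).
$$
So $(\Phi_{s\sigma'}(y),cs/2,d')$ is admissible, and comparing scores proves (B).

\smallskip
(C) {\it Let $F\colon\HH\to\CC^n$ be holomorphic with
$\phi(F(\omega))\le\phi_0+C\epsilon(1+|\omega|)^{1/2}$. If
$|F(ia)-x_0|\le\epsilon$ for some $a\in[c,1/c]$, then}
$$
|\re g(F(\omega))|+|F(\omega)-x_0|^2\le C\epsilon\,(1+|\omega|^2)/\im\omega .
$$
Indeed, the harmonic function $C\epsilon\re\sqrt{1-i\omega}-\re g\circ F$ majorizes
$|F-x_0|^2$ and is $O(\epsilon)$ at $ia$. Apply Harnack's inequality.

\smallskip
{\it Step 2: the extremal orbit.} Let $L\ge1$ be a constant with $LsdT\le1$, and
put $S=LT$. In Steps 2--4 the constants do not depend on $L$, nor on the constant
$R$ below, provided $T$ is large in terms of $L$ and $R$.

On $\overline\HH$ define $P(\omega)=\omega+i(-i\omega)^{2/3}$, so that
$$
\im P(\omega)\ge\im\omega+\tfrac12|\omega|^{2/3}.
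$$
Put $F(\omega)=\Phi_{s(i/2+P(\omega))}(x)$. Then $F(ia)=x_0$, where
$a+a^{2/3}=1/2$. By (B), (C) and Cauchy's estimates,
$$
|F'(\omega)|\le C\epsilon^{1/2}(1+|\omega|)(\im\omega)^{-3/2}.
$$
Consider the convex domain
$$
\Delta=\tfrac{ia}2+S\cdot\{\omega:\im\omega>|\omega|^{4/3}\}.
$$
A point of $\overline\Delta$ has the form $ia/2+\varrho e$, with $|e|=1$,
$\alpha=\im e>0$ and $0\le\varrho\le\alpha^3S$. The image under $F$ of the segment
from $ia/2$ to this point has length at most
$$
C(\epsilon\varrho/\alpha^3)^{1/2}\le C(L\eta)^{1/2}=o(1).
$$
On the segment, $|P'|\le C$ and $\im(eP')\ge\alpha$. So the integral in Lemma
\ref{depth} is at most $Cs\varrho/\alpha\le CsS\le C/d$. The same lemma gives
$\delta(F(ia/2))\ge cd$. Thus there is $c_0>0$ such that
\begin{equation}\label{stay}
|F-x_0|=o(1)\quad\text{and}\quad\delta\circ F\ge2c_0d
\qquad\text{on }\overline\Delta .
\end{equation}

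{\it Step 3: nearby points have long lifetimes.} Let $\nn$ be the normal at the
boundary point nearest to $x_0$. Let $R\ge0$, and let $\mathcal K$ be the
$c_0$-neighborhood of the segment $[0,R\nn]$. By \eqref{stay}, the points
$F(\omega)+dv$ with $\omega\in\overline\Delta$ and $v\in\mathcal K$ lie in $\Omega$
and have $\delta\ge c_0d$.

Let $\kappa\colon\DD\to\mathcal K$ be holomorphic with $\kappa(0)=0$. For a large
constant $N$ and $|\zeta|<e^{-N/L}$, put
$$
y(\omega)=F(\omega)+d\,\kappa\big(\zeta e^{iN(\omega-ia)/L}\big),\qquad
x'=y(ia)=x_0+d\,\kappa(\zeta).
$$
On the arc of $\partial\Delta$ where $\im\omega\ge(S+a)/2$, we have
$|y-F|\le e^{-NT/3}$. Since $d\ge e^{-CT}$, we can fix $N$ so that Lemma
\ref{dist}(1) gives $U\circ y\ge sS/2$ on this arc.

Let $\xi$ be the conformal map of $\Delta$ onto the strip $0<\im\xi<S/2$ that takes
this arc onto the upper edge and is symmetric about the imaginary axis. Since
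$U\circ y$ is positive and superharmonic, $U\circ y\ge s\im\xi$. The domain
$\Delta$ is similar to a fixed $\mathcal C^{1,1/3}$ domain. So Kellogg's theorem
gives $\xi(ia)=ib$ with $c\le b\le C$.

Substitute $\xi=ib/2+P(k)$. Then $y$ becomes a map $\tilde y$ of the closed
half-disc $\{|k|\le S/8,\ \im k\ge0\}$, with
\begin{equation}\label{long}
U(\tilde y(k))/s\ge b/2+\im k+\tfrac12|k|^{2/3}.
\end{equation}
Moreover $\tilde y(k_0)=x'$, where $k_0$ is purely imaginary and
$c\le\im k_0\le C$.

\smallskip
{\it Step 4: nearby orbits are almost extremal.} The backward orbit of $x'$ may
leave $\Omega$, so we estimate it by forward orbits of other points. Fix
$\omega\in\HH$ and put $\sigma=k_0/2+P(\omega)$. By \eqref{long}, the function
$$
k\longmapsto\phi\big(\Phi_{s(\sigma-k)}(\tilde y(k))\big)-\phi_0
$$
is defined and subharmonic on the half-disc. On the diameter, (B) bounds it by
$C\epsilon(1+|\omega|+|k|)^{1/2}$. On the semicircle, (A) bounds it by
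$2\epsilon T$, and the semicircle has harmonic measure $O(1/S)$ at $k_0$. Hence
$$
\phi\big(\Phi_{s(P(\omega)-k_0/2)}(x')\big)\le\phi_0+C\epsilon(1+|\omega|)^{1/2}.
$$
Now (C) applies to this map of $\omega$. We conclude that, for some $c_1\in(0,1)$,
\begin{equation}\label{near}
U(x')>c_1s,\qquad|\re g(\Phi_\tau(x'))|\le C\epsilon\quad\text{for }|\tau|\le c_1s .
\end{equation}

{\it Step 5: conclusion.} Given $R\ge1$, the Riemann mapping theorem in the line
$\CC\nn$ gives $L=L(R)\ge R$ such that $R\nn=\kappa(\zeta)$ for some $\kappa,\zeta$
as in Step 3. Suppose that $LsdT\le1$. Then $(x_0+Rd\nn,\,c_1s,\,Rd)$ is admissible.
By \eqref{near}, its score exceeds that of $(x,s,d)$ by at least
$\epsilon(\beta\log R-C)$. For a fixed large $R$ this is impossible. Therefore
$sdT\ge c$.

Finally take $L=1$ and $\kappa(\zeta)=c_0\zeta v$ with $|v|=1$. By \eqref{near},
$$
|Xg|\le C\epsilon/s\le C\eta d\qquad\text{on }B(x_0,c_0e^{-N}d).
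$$
By Cauchy's estimates the gradient of $Xg$ at $x_0$ is $O(\eta)$. As $T\to\infty$,
a subsequence of the points $x_0$ tends to some $q\in Z$ with $\phi(q)=M$. Since
$dg(x_0)=2\partial\phi(x_0)$, we get $\partial\phi(q)\circ dX(q)=0$.
\end{proof}

Call $q\in Z$ {\it extreme} if it is a farthest point of $Z$ from some point of
$\CC^n$. If such a point is taken as the origin, there is a complex linear function
$f_0$ with
\begin{equation}\label{peak}
|x|^2+\re f_0(x)\le0\qquad(x\in Z).
\end{equation}

\begin{lemma}\label{zero}
If $q\in Z$ is extreme, then $dX(q)=0$.
\end{lemma}

\begin{proof}
Let $q=0$. Suppose that the vector field $Y=dX\cdot v$ has $Y(0)\ne0$ for some
$v\in\CC^n$. Choose a linear function $l_0$ of norm $1/2$ with $l_0(Y(0))\ne0$. One
of the polynomials $f=f_0$ and $f=f_0+l_0^2$ has $\mu:=Y(Yf)(0)\ne0$. Both satisfy
$\re f\le-|x|^2/2$ on $Z$.

By Proposition \ref{key}, $Yf(0)=0$. Let $l$ be the linear part of $Yf$ at $0$, so
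that $Yl(0)=\mu$. For small $t\in\CC$, apply the proposition to $f+tl$, and call
the resulting point $q_t$. Since $\re(f+tl)(q_t)\ge0$, we have $q_t=O(|t|)$ and
$\re(t\,l(q_t))\ge0$. On the other hand,
$$
0=Y(f+tl)(q_t)=l(q_t)+t\mu+O(|t|^2).
$$
Thus $\re(t^2\mu)\le C|t|^3$ for all small $t$, which contradicts $\mu\ne0$.
\end{proof}

\section{Finite type, stably-interior points and the semicontinuity theorem}

Let $q\in Z$ be extreme. Choose unitary coordinates $x=(z,w)$ centered at $q$ in
which $r=-\im w+O(|x|^2)$.

We shall use the following consequence of \eqref{life}, \eqref{hull} and
\eqref{peak}. Any limit of points $\Phi_\tau(y)$ with $U(y)+\im\tau\to\infty$
satisfies $|x|^2+\re f_0\le0$. So, by the maximum principle for $\re f_0$:

\begin{itemize}
\item[$(*)$] \it A holomorphic map from a connected open set whose values are such
limits, and which takes the value $0$, is constant.
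\end{itemize}

\begin{lemma}\label{para}
As $s\to\infty$, $\Phi_{is}\to q$ locally uniformly on $\Omega$. Moreover
$Z=\{q\}$, and
$$
X=X_2+O(|x|^3),\qquad X_2(z,w)=(wBz+w^2e,\ w^2),
$$
where $e\in\CC^{n-1}$ and all eigenvalues of the matrix $B$ have positive real part.
\end{lemma}

\begin{proof}
By Lemma \ref{zero}, the Taylor series of $X$ begins with a quadratic part
$X_2=(X_2^z,X_2^w)$.

\smallskip
{\it The normal component.} Consider $U_\epsilon(x)=\epsilon U(\epsilon x)$ on
compact subsets of $\{\im w>0\}$. In the disc $|w-i\varrho|<\varrho$, the small disc
$|w-i\epsilon|\le\epsilon/2$ has harmonic measure at least $c\epsilon/\varrho$ at
the center. Since $U$ is finite, no sequence $U_\epsilon$ with $\epsilon\to0$ tends
to $+\infty$ locally uniformly. So some such sequence converges in $L^1_{\rm loc}$
to a plurisuperharmonic function $U_0\ge0$. By Liouville's theorem $U_0$ is
independent of $z$.

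By \eqref{life}, $XU=1/(2i)$ in the sense of distributions. Hence
$X_2^w\,\partial_wU_0=1/(2i)$. It follows that $X_2^w=aw^2$ with $a\ne0$, and that
$U_0=\im(-1/(aw))+\text{const}$. Since $U_0\ge0$, we have $a>0$, and the constant
is nonnegative. Rescale $X$ so that $a=1$.

\smallskip
{\it The tangential component.} Fix a unit vector $v\in\CC^{n-1}$ and a large $R$.
The disc $\{(Rwv,w):|w-i\varrho|<\varrho\}$, with $\varrho=cR^{-2}$, lies in
$\Omega$. By Hartogs' lemma, $U\ge1/(2\epsilon)$ on its part
$|w-i\epsilon|\le\epsilon/2$ for arbitrarily small $\epsilon$. So $U\ge c/\varrho$
at its center $x_R$.

By $(*)$, the maps $\sigma\mapsto\Phi_{\sigma/\varrho}(x_R)$, on a fixed small disc
about $0$, converge to a constant as $R\to\infty$. Their derivatives
$X(x_R)/\varrho$ at $0$ tend to a nonzero multiple of $X_2(v,0)$. So $X_2(v,0)=0$,
and $X_2$ has the stated form.

\smallskip
{\it The eigenvalues.} Choose $\alpha\in(2/3,1)$ that is not the real part of an
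eigenvalue of $B$. In the equation $dx/ds=iX(x)$, substitute $z=s^{-\alpha}\zeta$
and $w=i\omega/s$. For large $s$, the points with $(\zeta,\omega)$ near $(0,1)$ lie
in $\Omega$. In the time $\log s$ the equation becomes
$$
\zeta'=(\alpha-\omega B)\zeta+O(s^{-c}),\qquad\omega'=\omega-\omega^2+O(s^{-c}),
$$
with the errors estimated in $\mathcal C^1$. This is an exponentially small
perturbation of a system with a hyperbolic equilibrium at $(0,1)$. By the stable
manifold theorem \cite{CL}, some solution tends exponentially to $(0,1)$. So
$\Phi_{is}(x_1)\to0$ for some $x_1\in\Omega$. By $(*)$, $\Phi_{is}\to0$ on all of
$\Omega$.

The variational equation along this solution has the matrix
$\operatorname{diag}(\alpha-B,-1)+O(s^{-c})$. So, if $v$ is an eigenvector of $B$
with eigenvalue $\mu$, it has a solution asymptotic to $s^{\alpha-\mu}(v,0)$
\cite{CL}. In the original coordinates its $z$-component is asymptotic to
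$s^{-\mu}v$. Since $d\Phi_{is}(x_1)\to0$, we get $\re\mu>0$.

Finally, every extreme point of $Z$ is the limit of $\Phi_{is}$. In particular this
holds for a point of $Z$ farthest from $q$, and so $Z=\{q\}$.
\end{proof}

\begin{lemma}\label{type}
The point $q$ is of finite type.
\end{lemma}

\begin{proof}
Suppose not. A smooth real hypersurface contains a nonconstant formal complex curve
through each of its points of infinite type \cite{FLZ}. So there are $m\ge1$ and
$a\in\CC^{n-1}\setminus\{0\}$ such that, for every $K$, some polynomial curve
satisfies
$$
\gamma(\zeta)=(a\zeta^m,0)+O(|\zeta|^{m+1}),\qquad r\circ\gamma=O(|\zeta|^{2K}).
$$
We fix a small $b>0$, depending on $m$ and $B$, and then a large $K$. Let
$T\to\infty$ and put $\varrho=T^{-1/K}$.

Let $\vartheta(\zeta)=\arg\theta_{\gamma(\zeta)}(0,1)$. Solving a Dirichlet problem,
we find a holomorphic function $k=O(\varrho)$ on $|\zeta|<\varrho$, continuous up to
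the boundary, such that $k(0)=0$ and $\im k+\vartheta$ equals a constant
$\vartheta_0$ on $|\zeta|=\varrho$. Choose $t=\pm T$ with $t\vartheta_0\ge0$, and put
$$
w_0=\frac1{t-iT^{1-b}},\qquad\Pi(\zeta,w)=\gamma(\zeta)+(0,we^{k(\zeta)}).
$$
We estimate in two ways the coefficient $V$ of $\zeta^m$ in the Taylor series of
$z\circ\Phi_t\circ\Pi(\zeta,w_0)$.

Let $w$ lie on the segment $I=[w_0,w_0+i/T]$. Then $\im w\ge cT^{-1-b}$ and
$$
r(\Pi(\zeta,w))=-(1+o(1))\im\big(we^{i(\im k+\vartheta)}\big)+O(T^{-2}).
$$
So $\Pi(\zeta,w)\in\Omega$ if $|\zeta|=\varrho$, if $\zeta=0$, or if $w=w_0+i/T$.
Cauchy's formula over $|\zeta|=\varrho$ for the $m$-th Taylor coefficient of
$z\circ\Phi_t\circ\Pi(\cdot,w)$ therefore holds for $w$ near $w_0+i/T$. Both sides
are holomorphic near $I$, so it holds at $w_0$ as well. Thus
\begin{equation}\label{upper}
|V|\le C\varrho^{-m}=CT^{m/K}.
\end{equation}

Next, the flow of $X_2$ has the form
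$$
(z,w)\longmapsto\Big((1-uw)^{-B}z+\chi(u,w),\ \frac w{1-uw}\Big).
$$
Start it in the ball $\mathcal B$ of radius $T^{-1-2b}$ about $(0,w_0)$, and let $u$
run from $0$ to $t$. Then $|1-uw|\ge cT^{-b}$. So the trajectories are
$O(T^{-1+Cb})$, and the transition matrices of their variational equations are
$O(T^{Cb})$. By variation of constants, the maximal deviation $D$ of the flow of $X$
from this flow, up to any time $u$, satisfies $D\le CT^{1+Cb}(D^2+T^{-3})$. By
continuity in $u$ we get $D\le T^{-3/2}$. Hence, on $\mathcal B$,
$$
z\circ\Phi_t(z,w)=(1-tw)^{-B}z+\chi(t,w)+O(T^{-3/2}).
$$

To compute $V$ we may replace $\Pi(\cdot,w_0)$ by $(a\zeta^m,w_0e^{k(\zeta)})$,
which has the same $m$-jet. Apply Cauchy's estimates to the term $\chi$ on
$|\zeta|=\varrho T^{-3b}$, and to the error term on $|\zeta|^m=T^{-1-3b}$. Both
contributions are $o(1)$, so
$$
V=(1-tw_0)^{-B}a+o(1).
$$
Now $|1-tw_0|\sim T^{-b}$. Hence $|V|\ge cT^{b\mu}$, where $\mu>0$ is smaller than
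the real parts of all eigenvalues of $B$. For $K>m/(b\mu)$ this contradicts
\eqref{upper}.
\end{proof}

Both main theorems follow from the next statement.

\begin{theorem}\label{both}
Let $\Omega$ be a bounded domain with $\mathcal C^\infty$ boundary, and let
$\Omega_j\to\Omega$ in the $\mathcal C^2$-topology. If some sequence
$\varphi_j\in\aut{\Omega_j}$ converges to a constant, then $\aut\Omega$ is
noncompact and every point of $\partial\Omega$ is of finite type.
\end{theorem}

\begin{proof}
Let $X$ and $q$ be as above. We saw in Lemma \ref{dist} that $\log|J_\tau(p)|$ is
the Poisson integral of its boundary values, and $J_{is}(p)\to0$ by Lemma
\ref{para}. So $J_{t_k}(p)\to0$ for some real $t_k$. Thus $\aut\Omega$ is
noncompact. By \eqref{dich}, $\Phi_{t_k}(y)$ tends to $\partial\Omega$ for every
$y\in\overline\Omega$.

Let $x\in\partial\Omega$. Passing to a subsequence, assume that
$\Phi_{t_k}(x)\to x'$. The holomorphic map
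$$
\tau\longmapsto\Phi_\tau(x')=\lim_k\Phi_{t_k}(\Phi_\tau(x))
$$
sends $\HH$ into $\partial\Omega$. Along the imaginary axis it tends to $q$, because
$|X\circ\Phi_{is}|\le C/s$ and $Z=\{q\}$.

Finite type is an open condition \cite{DA}. So, by Lemma \ref{type}, there are no
boundary discs near $q$. The map above is therefore constant, and $x'=q$. Hence
$\Phi_{t_k}(x)$ is of finite type for large $k$. Since $\Phi_{t_k}$ is a smooth
diffeomorphism of $\overline\Omega$, holomorphic inside, $x$ is of finite type too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi_j(p)$ tend to a boundary point that lies on no boundary disc. By
\eqref{dich}, a subsequence of $\varphi_j$ converges to a map into $\partial\Omega$.
This map is constant on each small disc through $p$, and hence constant. Apply
Theorem \ref{both} with $\Omega_j=\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semi}]
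Let $\varphi$ be a subsequential limit of maps $\varphi_j\in\aut{\Omega_j}$. If
$\varphi(\Omega)\subset\partial\Omega$, then $\varphi$ is constant, and Theorem
\ref{both} contradicts the compactness of $\aut\Omega$. So $\varphi\in\aut\Omega$ by
\eqref{dich}. In the language of \cite{GrK}, every point of $\Omega$ is
stably-interior. In particular $\aut{\Omega_j}$ is compact for large $j$.

It remains to quote the following consequence of the theorems of Ebin and of
Montgomery and Samelson (\cite[Section 2]{GKKS}, \cite[Section 2]{GrK}). If
$\aut\Omega$ and the $\aut{\Omega_j}$ are compact, and all subsequential limits of
sequences $\varphi_j\in\aut{\Omega_j}$ belong to $\aut\Omega$, then
$\aut{\Omega_j}$ is isomorphic to a Lie subgroup of $\aut\Omega$ for large $j$.
\end{proof}

\begin{remark}\label{last}
The hypothesis on boundary discs served only to make the limit $\varphi$ constant.
If $\varphi$ is not constant, the normal may turn along its image. The construction
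of Proposition \ref{flow} then produces half-planes of admissible times that vary
from point to point, and it need not give a one-parameter group. This is what
separates Theorem \ref{main} from the conjecture in full generality.
\end{remark}

\end{document}
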